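\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\tr}{\widetilde\rho}

\begin{document}

\title{Large-Data Asymptotics of One-Dimensional Hartree Equations\\ with Slowly Decaying Repulsive Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the one-dimensional Hartree equation with the repulsive interaction $|x|^{-\gamma}$, $0<\gamma<1$. Throughout the range $\frac12<\gamma<1$ we prove modified scattering, with a polynomial rate, for every initial datum of finite energy and variance. No smallness, analyticity or symmetry is assumed, and density matrices of infinite rank are allowed. Earlier work in this range required small, exponentially localized data. For $0<\gamma\le\frac12$ we determine the exact growth exponent of the Galilean norm of every nonzero solution.

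The proof rests on a virial inequality whose multiplier is a regularized optimal transport map from the rescaled density to its own limit. Displacement convexity of the interaction energy then replaces the derivative estimates for which analyticity was needed.
\end{abstract}

\section{Introduction}
We are concerned with the Cauchy problem
\begin{equation}\label{eqn:Hartree}
 i\partial_tu=-\tfrac12\partial_x^2u+(W*|u|^2)u,\qquad u|_{t=0}=u_0,\qquad W(x)=|x|^{-\gamma},
\end{equation}
on the real line, where $0<\gamma<1$. The data are arbitrary elements of
\[
 \Sigma=\{f\in H^1(\RR):xf\in L^2(\RR)\},
\]
so any positive coupling constant can be absorbed into $u$. We let $u$ take values in $\mathbb C$ or in $\ell^2$. In the second case $\Gamma=\sum_n|u_n\rangle\langle u_n|$ is a density matrix of arbitrary rank, and it solves $i\partial_t\Gamma=[-\frac12\partial_x^2+W*\rho_\Gamma,\Gamma]$ with $\rho_\Gamma=|u|^2$.

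\subsection{Long-range scattering and earlier results}
Along the rays $x=tv$, the potential of a dispersing solution has size $t^{-\gamma}$. For $\gamma\le1$ this is not integrable, and the free asymptotics must be corrected by a phase. The phase grows like $t^{1-\gamma}$ when $\gamma<1$. Further divergent corrections appear when $\gamma\le\frac12$.

In higher dimensions the small-data theory is well developed. See Hayashi and Naumkin \cite{HN01} and Nakanishi \cite{Nak} for $\frac12<\gamma<1$, and Huang and Xie \cite{HX} for $\gamma\le\frac12$ in three dimensions. Ginibre and Velo \cite{GV1,GV2} constructed modified wave operators for large prescribed final states.

In one dimension, Hayashi, Kaikina and Naumkin \cite{HKN} proved modified scattering for $\frac12<\gamma<1$ and small, exponentially localized data. Wave operators were constructed in Gevrey classes in \cite{GV3}. Yang and You \cite{YY}, whose paper is our starting point, treated the soft Coulomb kernel $\langle x\rangle^{-1}$, again for small, exponentially localized data. They found a phase of order $(\log t)^2$, and they raised the questions of weakening analyticity and of passing to density matrices.

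For arbitrary initial data, the results in the literature that we know of concern the borderline decay $t^{-1}$. Deift and Zhou \cite{DZ} treated the defocusing cubic equation by inverse scattering. Georgiev and Ozawa \cite{GO} obtained a result conditional on sharp pointwise decay. For the three-dimensional repulsive Coulomb interaction, Hirata \cite{Hir} proved weak convergence of a corrected profile, and Xie \cite{Xie} recently proved modified scattering for all data in $\Sigma$. Below the borderline, Kawamoto and Mizutani \cite{KM} solved the final-state problem with large data for certain one-dimensional power nonlinearities. They mention the one-dimensional Hartree equation with $\gamma<1$ as a further problem.

\subsection{Derivative loss and large data}
Put
\begin{equation}\label{def:b}
 b(t,v)=(it)^{1/2}e^{-itv^2/2}u(t,tv),\qquad J(t)=x+it\partial_x,
\end{equation}
so that $\|\partial_vb\|_{L^2}=\|Ju\|_{L^2}$ and
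\begin{equation}\label{eqn:b}
 i\partial_tb+\frac1{2t^2}\partial_v^2b=t^{-\gamma}(W*|b|^2)b .
\end{equation}
In one dimension, convolution with $W$ gains only $1-\gamma$ derivatives. The standard energy estimates for the amplitude and phase of $b$ therefore lose derivatives. This is why \cite{HKN,GV3,YY} work in analytic or Gevrey spaces.

For large data one has the pseudoconformal law, which gives $\|Ju\|_{L^2}\lesssim t^{1-\gamma/2}$. The dispersive term in \eqref{eqn:b} becomes a perturbation when
\begin{equation}\label{eqn:threshold}
 \int_1^\infty t^{-2}\|Ju(t)\|_{L^2}^2\,dt<\infty .
\end{equation}
At the Coulomb exponent, the pseudoconformal law yields exactly \eqref{eqn:threshold}, and this is an essential input in \cite{Xie}. For $\gamma<1$ it misses \eqref{eqn:threshold} by the power $t^{1-\gamma}$. We show that \eqref{eqn:threshold} nevertheless holds for all data when $\gamma>\frac12$, and that it fails for all nonzero data when $\gamma\le\frac12$.

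\subsection{Main results}
Let $\Lambda_\ell(v)=(\pi\ell\cosh(v/\ell))^{-1}$, and set $\ell(\tau)=2^{-n/2}$ for $2^n\le\tau<2^{n+1}$. Our phase is the accumulated mean field, averaged at the scale $\ell(\tau)\sim\tau^{-1/2}$:
\begin{equation}\label{def:Phi}
 \Phi(t,v)=\int_1^t\tau^{-\gamma}\big(\Lambda_{\ell(\tau)}*W*|b(\tau)|^2\big)(v)\,d\tau .
\end{equation}

\begin{theorem}\label{thm:main}
Let $\frac12<\gamma<1$. There is $\delta=\delta(\gamma)>0$ with the following property. For every $u_0\in\Sigma$ there is $u_\infty\in L^2$, with $\|u_\infty\|_{L^2}=\|u_0\|_{L^2}$, such that the solution of \eqref{eqn:Hartree} satisfies, for $t\ge1$ and $2\le p\le4$,
\begin{gather}
 \|u(t)\|_{L^p}\lesssim t^{-1/2+1/p},\qquad \|J(t)u(t)\|_{L^2}\lesssim t^{1/2-\delta},\label{est:decay}\\
 \big\|u(t)-e^{it\partial_x^2/2-i\Phi(t,-i\partial_x)}u_\infty\big\|_{L^2}\lesssim t^{-\delta},\label{est:ms}\\
 u(t,x)=(it)^{-1/2}e^{ix^2/(2t)-i\Phi(t,x/t)}\,\widehat{u_\infty}(x/t)+O_{L^p}\big(t^{-1/2+1/p-\delta}\big).\label{est:formula}
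\end{gather}
The leading term of the phase is determined by $u_\infty$:
\begin{equation}\label{est:phase}
 \Big\|\Phi(t)-\frac{t^{1-\gamma}}{1-\gamma}\,W*|\widehat{u_\infty}|^2\Big\|_{L^2}\lesssim t^{1-\gamma-\delta}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:small}
Let $0<\gamma\le\frac12$, $0\ne u_0\in\Sigma$ and $\epsilon>0$. For all large $t$,
\[
 t^{1-\gamma}\lesssim\|J(t)u(t)\|_{L^2}\lesssim t^{1-\gamma+\epsilon}.
\]
The density $|b(t)|^2$ converges to a measure $\rho_\infty$ at the rate $t^{-\gamma+\epsilon}$ in the quadratic Wasserstein distance. If $\gamma>\frac{3-\sqrt5}2$, then $\rho_\infty\in L^1$ and the convergence also holds in $L^1$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Theorem \ref{thm:main} covers the whole range of exponents for which \cite{HKN} obtained modified scattering of small solutions. The $L^p$ decay in \eqref{est:decay} is that of free waves.
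\item For density matrices, \eqref{est:ms} gives convergence of the corrected profile of $\Gamma(t)$ in trace norm, since all orbitals have the same phase.
\item The phase \eqref{def:Phi} is built from the density of the solution, like the gauge used in the proof in \cite{YY}. We do not prove that it can be replaced in \eqref{est:ms} by its leading term. Nor do we prove decay in $L^\infty$.
\end{enumerate}
\end{remark}

\subsection{Idea of proof}
In the time $s=1/t$, \eqref{eqn:b} becomes a Hartree equation with the coupling $g(s)=s^{\gamma-2}$. Let $K$ be its kinetic energy and $P$ its interaction energy. Then \eqref{eqn:threshold} says that $\int_0^1K\,ds<\infty$.

For motivation, consider classical particles on the line with ordered positions $X(s)$, which solve $\ddot X=-g\nabla P(X)$. On ordered configurations $P$ is convex. This is the one-dimensional form of McCann's displacement convexity; see \cite{McC,Blo,CFP}. If $X_\infty$ is the limit of $X$ as $s\to0$, then $I=\frac12|X-X_\infty|^2$ satisfies
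\[
 I''\le2K-g\big(P(X)-P(X_\infty)\big).
\]
So the relative energy $H=K+g(P(X)-P(X_\infty))$ is at most $3K$ on average. On the other hand, the energy identity gives $\int H\approx\frac{2-\gamma}{1-\gamma}\int K$. The two facts combine to bound $\int K$ precisely when $\frac{2-\gamma}{1-\gamma}>3$, that is, when $\gamma>\frac12$. The same use of convexity underlies the decay rates for Nesterov's equation \cite{ACR}.

For the Schr\"odinger equation, the corresponding multiplier is the monotone map transporting the density to its limit. For a uniform target this is the interaction Morawetz multiplier of \cite{CGT,PV}. For a general target, the quantum pressure produces a term with no sign. Our main step is to replace the transport map by the solution $T$ of
\[
 -cT''+m_*(T)=m ,
\]
where $m$ and $m_*$ are the distribution functions of the density and of a smoothed target, and $c>0$ is small. The classical signs survive this regularization. The remaining quantum errors are significant only where $T'$ is large, and there they are absorbed by the strict convexity of $P$.

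The resulting inequality holds for every target. Taking the limiting density as the target gives \eqref{eqn:threshold}. Taking the density at a given time gives bounds that are pointwise in time. Finally, we identify the phase by averaging the wave function over short windows, after removing its local phase gradient by means of the current. Here we use gauge-covariant amplitude truncations, as in \cite{Xie}, and a stress-tensor identity of the kind used in \cite{Ser}.

\subsection{Future directions}
For $\gamma\le\frac12$ we do not identify the phase, and large-data modified scattering remains open in that sense. By Theorem \ref{thm:small}, a proof would have to subtract the mean flow from the kinetic energy. Attractive interactions, exchange terms and higher dimensions are outside our method, since in each case the convexity is lost.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} contains the basic identities. Section \ref{sec:transport} constructs the multiplier and proves the virial inequality. Section \ref{sec:nonlinear} derives the growth and decay bounds and proves Theorem \ref{thm:small}. Section \ref{sec:scattering} completes the proof of Theorem \ref{thm:main}.

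\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
The Fourier transform is unitary, and $x_+=\max\{x,0\}$. Implicit constants may depend on $\gamma$, on $u_0$, and on exponents that have been fixed. We assume $M:=\|u_0\|_{L^2}^2>0$. The interaction energy of a measure $\varrho$ is
\[
 P[\varrho]=\frac12\iint W(v-y)\,d\varrho(v)\,d\varrho(y)=c_\gamma\int|k|^{\gamma-1}|\widehat\varrho(k)|^2dk,\qquad c_\gamma>0 .
\]

Since $W\in L^1+L^\infty$, the nonlinearity in \eqref{eqn:Hartree} is locally Lipschitz on $\Sigma$ and on $H^n$, $n\ge1$. The standard theory \cite{Caz}, which applies unchanged to $\ell^2$-valued functions, gives a unique solution $u\in C(\RR;\Sigma)$. It conserves mass and energy, depends continuously on the data in $H^1$, and retains $H^n$ regularity. The identities below follow by approximation with smooth solutions.

\subsection{Pseudoconformal transformation}
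For $0<s\le1$, set $\psi(s)=\overline{b(1/s)}$. Then $\psi\in C((0,1];\Sigma)$ and
\begin{equation}\label{eqn:psi}
 i\partial_s\psi=-\tfrac12\psi''+gV\psi,\qquad g=s^{\gamma-2},\quad V=W*\rho,\quad\rho=|\psi|^2 .
\end{equation}
Primes denote derivatives in $v$, except on functions of $s$ alone. Let $j=\operatorname{Im}(\overline\psi\cdot\psi')$ and $K=\frac12\|\psi'\|_{L^2}^2$. We have $|j|\le\rho^{1/2}|\psi'|$, $|\rho'|\le2\rho^{1/2}|\psi'|$, and
\begin{equation}\label{eqn:hydro}
 \partial_s\rho=-j',\qquad\partial_sj=-\big(|\psi'|^2-\tfrac14\rho''\big)'-g\rho V'.
\end{equation}
In particular, if $\zeta\in W^{2,\infty}$ or $\zeta(v)=v$, then
\begin{equation}\label{eqn:momentum}
 \frac d{ds}\int j\zeta=\int\zeta'|\psi'|^2+\frac14\int\zeta''\rho'-g\int\rho V'\zeta .
\end{equation}
The pseudoconformal law states that
\begin{equation}\label{eqn:energy}
 \mathcal E:=K/g+P[\rho]\qquad\text{satisfies}\qquad\mathcal E'=(2-\gamma)s^{1-\gamma}K .
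\end{equation}
Thus $\mathcal E$ is nondecreasing, $\mathcal E_0=\lim_{s\to0}\mathcal E(s)$ exists, and $\int_0^1s^{1-\gamma}K\,ds<\infty$. We write
\begin{equation}\label{def:H}
 H(s):=K+g\big(P[\rho]-\mathcal E_0\big)=(2-\gamma)s^{\gamma-2}\int_0^s\tau^{1-\gamma}K(\tau)\,d\tau .
\end{equation}

\subsection{Transport distance and smoothing}
Let $\varrho_1,\varrho_2$ be nonnegative measures of mass $M$ with finite second moments. Denote their distribution functions by $m_1,m_2$, and the generalized inverses of these by $X_1,X_2$. The quadratic Wasserstein distance is $d(\varrho_1,\varrho_2)=\|X_1-X_2\|_{L^2(0,M)}$. By Fubini's theorem,
\[
 \iint_{v<y}\big(m_1(v)-m_2(y)\big)_+dv\,dy=\frac12\int_0^M(X_2-X_1)_+^2 .
\]
Adding the symmetric identity gives
\begin{equation}\label{eqn:area}
 \frac12d(\varrho_1,\varrho_2)^2=\int_\RR\,\sup_{z\in\RR}\int_v^z\big(m_1(v)-m_2(y)\big)\,dy\,dv .
\end{equation}
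We also use the Benamou--Brenier inequality \cite[Theorem 8.3.1]{AGS}. If a weakly continuous curve satisfies $\partial_\theta\varrho_\theta+j_\theta'=0$, then
\begin{equation}\label{est:BB}
 d(\varrho_{\theta_1},\varrho_{\theta_2})\le\int_{\theta_1}^{\theta_2}\Big(\int j_\theta^2/\varrho_\theta\Big)^{1/2}d\theta .
\end{equation}
By Cauchy--Schwarz, $\int_0^1K^{1/2}ds<\infty$. Hence $\rho(s)$ has a limit $\rho_\infty$ as $s\to0$, and
\begin{equation}\label{est:limit}
 d(\rho(s),\rho_\infty)\le\int_0^s(2K)^{1/2}d\tau,\qquad P[\rho_\infty]\le\mathcal E_0 .
\end{equation}
The second inequality is lower semicontinuity of $P$. We call the measures $\rho_\infty$ and $\rho(s)$, $0<s\le1$, \emph{admissible}. Their second moments and interaction energies are uniformly bounded. For any $f\ge0$ with bounded second moment, splitting at $|v|=r^{-1/3}$ gives
\begin{equation}\label{est:low}
 \int_{\{f\le r\}}f\lesssim r^{2/3}.
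\end{equation}

The kernel $\Lambda_L$ has integral one, and convolution with it has the symbol $\operatorname{sech}(\pi Lk/2)$. Moreover,
\begin{equation}\label{est:Lambda}
 |\Lambda_L'|\le L^{-1}\Lambda_L,\qquad|\Lambda_L''|\le L^{-2}\Lambda_L,\qquad\int_{|y|>|v|}\Lambda_L(y)\,dy\le4L\Lambda_L(v).
\end{equation}
Smoothing lowers the energy by the amount
\begin{equation}\label{def:S}
 S_L[\varrho]:=P[\varrho]-P[\Lambda_L*\varrho]\sim\int|k|^{\gamma-1}\min\{1,L^2k^2\}|\widehat\varrho|^2dk .
\end{equation}
This gain also controls the distance by which the measure is moved.

\begin{lemma}\label{lem:smoothing}
For admissible $\varrho$, $0<L\le1$ and $r>0$,
\[
 d(\varrho,\Lambda_L*\varrho)^2\lesssim r^{-1}L^{1+\gamma}S_L[\varrho]+L^2r^{2/3}.
\]
\end{lemma}
\begin{proof}
Let $\rho_*=\Lambda_L*\varrho$, and let $h$ be the difference of the distribution functions of $\varrho$ and $\rho_*$. As in \cite{Pey}, we apply \eqref{est:BB} to $(1-\theta)\rho_*+\theta\varrho\ge(1-\theta)\rho_*$ and obtain $d^2\le4\int h^2/\rho_*$. Plancherel's theorem and \eqref{def:S} give $\|h\|_{L^2}^2\lesssim L^{1+\gamma}S_L[\varrho]$, which we use where $\rho_*>r$. Where $\rho_*\le r$, we use \eqref{est:low} and the bound $|h|\le4L\rho_*$, which follows from \eqref{est:Lambda}.
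\end{proof}

\section{A regularized transport map}\label{sec:transport}
Fix $c>0$, $L>0$ and an admissible $\varrho$, all independent of $s$. Let $\rho_*=\Lambda_L*\varrho$. Then $\rho_*$ is smooth and positive, and
\begin{equation}\label{est:target}
 |\rho_*'|\le L^{-1}\rho_*,\qquad|\rho_*''|\le L^{-2}\rho_* .
\end{equation}
Let $m_*$ and $m=m(s)$ be the distribution functions of $\rho_*$ and $\rho(s)$. The constants denoted by $C$ in this section depend only on $\gamma$.

\subsection{Construction}
Let $\mathcal H$ be the Hilbert space of real functions on $\RR$ with norm $(\xi(0)^2+\|\xi'\|_{L^2}^2)^{1/2}$. Define
\[
 \mathcal J_s(\xi)=\frac c2\int\xi'^2\,dv+\int_\RR\int_v^{v+\xi(v)}\big(m_*(y)-m(v)\big)\,dy\,dv .
\]

\begin{lemma}\label{lem:construction}
The functional $\mathcal J_s$ has a unique minimizer $\xi=\xi(s)$, and $\xi\in C^1((0,1];\mathcal H)$. Set
\[
 T=v+\xi,\qquad\lambda=T',\qquad\tr=\rho_*(T)\lambda,\qquad I(s)=-\mathcal J_s(\xi(s)).
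\]
Then
\begin{equation}\label{eqn:EL}
 c\lambda'=m_*(T)-m,\qquad c\lambda''=\tr-\rho .
\end{equation}
For each $s$, the function $\xi$ is bounded, $\inf\lambda>0$, and $\lambda''\in H^1\cap L^1$. At infinity, $\lambda\to1$ and $\lambda'=O(v^{-2})$. Moreover,
\begin{equation}\label{est:I}
 c\int(\lambda-1)_+^3\,dv\le2I\le d(\rho,\rho_*)^2 .
\end{equation}
\end{lemma}
\begin{proof}
Write $\mathcal J_s(\xi)=\frac c2\int\xi'^2+\int(m_*-m)\xi+\mathcal N(\xi)$, where
\[
 \mathcal N(\xi)=\int_\RR\int_0^{\xi(v)}\big(m_*(v+y)-m_*(v)\big)\,dy\,dv\ge0 .
\]
We have $|\xi(v)|\lesssim\|\xi\|_{\mathcal H}\langle v\rangle^{1/2}$. Finiteness of the second moments gives $m_*-m\in L^1(\langle v\rangle dv)\subset\mathcal H^*$. By \eqref{est:target}, $\rho_*$ is comparable to its averages over unit intervals, so that for every $R$
\[
 \int\langle v\rangle\sup_{|y|\le R\langle v\rangle^{1/2}}\rho_*(v+y)\,dv\lesssim_{R,L}\int\langle v\rangle^{3/2}\rho_*<\infty .
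\]
Hence $\mathcal J_s$ is of class $C^2$. Its Hessian $\int c\zeta'^2+\rho_*(v+\xi)\zeta^2$ is coercive on $\mathcal H$.

The set $\{\mathcal J_s\le0\}$ is bounded. Otherwise it contains an unbounded sequence $\xi_n$, and $\|\xi_n'\|_{L^2}^2+\mathcal N(\xi_n)\lesssim\|\xi_n\|_{\mathcal H}$. Along a subsequence, $\|\xi_n\|_{\mathcal H}\sim|\xi_n(0)|\to\infty$ and $\xi_n/\xi_n(0)\to1$ locally uniformly. If $\xi_n(0)\to+\infty$, Fatou's lemma gives $\liminf\mathcal N(\xi_n)/\xi_n(0)\ge\int(M-m_*)=\infty$, a contradiction. The other sign is symmetric.

Thus a unique minimizer exists, and it satisfies \eqref{eqn:EL}. Since $\partial_sm=-j$ and $\langle v\rangle j\in C((0,1];L^1)$, the implicit function theorem shows that $\xi$ is $C^1$ in $s$.

The function $m_*(T)-m$ is $O(v^{-2})$ and belongs to $L^1(\langle v\rangle dv)$. As $\xi'\in L^2$, it follows that $\xi'\to0$ at infinity and $\xi'\in L^1$. The regularity of $\lambda''$ follows from \eqref{eqn:EL}. Since $-c\lambda''+\rho_*(T)\lambda=\rho\ge0$ and $\lambda\to1$, the strong maximum principle gives $\inf\lambda>0$.

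We turn to \eqref{est:I}. Its second inequality follows from \eqref{eqn:area} by dropping the term $\frac c2\int\xi'^2$. For the first, substitute $m=m_*(T)-c\xi''$ in $\mathcal J_s$ and integrate by parts. The increasing map $T$ sends $\tr$ to $\rho_*$, so \eqref{eqn:area}, applied to $\tr$ and $\rho_*$, gives
\[
 2I=c\int\xi'^2+\int\tr\,\xi^2 .
\]
Also, $\int(\tr-\rho)\xi^2=c\int\xi'''\xi^2=c\int\xi'^3$. Hence $c\int(\xi'^2+\xi'^3)\le2I$. As $\xi'>-1$, the integrand is at least $(\xi')_+^3$.
\end{proof}

These properties justify all the integrations by parts in the rest of this section.

\subsection{The second derivative}
Let $\nu$ be the image of $\rho$ under $T$. Put $\beta(x)=x^{-\gamma}-1+\gamma(x-1)$, so that $\beta\ge0$ on $(0,\infty)$ and $\beta(x)\ge x/C$ for $x\ge4$. The defect in the convexity inequality is
\[
 B=\frac12\iint|v-y|^{-\gamma}\,\beta\Big(\frac{T(v)-T(y)}{v-y}\Big)\rho(v)\rho(y)\,dv\,dy\ge0 .
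\]

\begin{lemma}\label{lem:second}
The function $I$ is $C^2$, and
\[
 I''\le2K-\frac14\int\lambda'\rho'+g\big(P[\nu]-P[\rho]-B\big).
\]
\end{lemma}
\begin{proof}
By minimality, $I'=\int\xi\,\partial_sm=-\int j\xi$. Put $\zeta=-\partial_s\xi$. In a difference quotient of $\int j\xi$, we use $j\in C((0,1];\mathcal H^*)$ for the increment of $\xi$, and \eqref{eqn:momentum} for the increment of $j$. This gives
\[
 I''=2K-\int\lambda|\psi'|^2+\int j\zeta-\frac14\int\lambda'\rho'+g\int\rho V'\xi ,
\]
and the right side is continuous in $s$.

Differentiating \eqref{eqn:EL} in $s$ gives $-c\zeta''+\rho_*(T)\zeta=j$. Since $\rho/\lambda=\rho_*(T)-c\lambda''/\lambda$,
\[
 \int j\zeta=\int c\zeta'^2+\rho_*(T)\zeta^2=\int\frac\rho\lambda\zeta^2+c\int\Big(\zeta'-\frac{\lambda'}\lambda\zeta\Big)^2\ge\int\frac\rho\lambda\zeta^2 .
\]
On the other hand, $(\int j\zeta)^2\le\int\lambda|\psi'|^2\int\rho\zeta^2/\lambda$. Hence $\int j\zeta\le\int\lambda|\psi'|^2$.

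Finally, symmetrization gives
\[
 \int\rho V'\xi=-\frac\gamma2\iint|v-y|^{-\gamma}\Big(\frac{T(v)-T(y)}{v-y}-1\Big)\rho(v)\rho(y)\,dv\,dy=P[\nu]-P[\rho]-B.\qedhere
\]
\end{proof}

Two errors have to be estimated: the quantum term, and the difference between $\nu$ and the target.

\begin{lemma}\label{lem:errors}
We have
\begin{gather}
 -\int\lambda'\rho'\le CML^{-2}+2L^{-1}\int_{\{\lambda\ge8\}}\rho\lambda|\lambda'|,\label{est:quantum}\\
 P[\nu]-P[\rho_*]\le CcL^{1-\gamma}\Big(K+L^{-2}\int\rho\lambda^2\Big).\label{est:nu}
\end{gather}
\end{lemma}
\begin{proof}
We have $\rho=\tr-c\lambda''$ and $\tr'=\rho_*(T)\lambda'+\rho_*'(T)\lambda^2$. Therefore
\[
 \int\lambda'\rho'=\int\lambda'\tr'+c\int\lambda''^2\ge\int\rho_*(T)\lambda'^2-L^{-1}\int\tr\lambda|\lambda'| .
\]
Where $\lambda\le16$, we use $L^{-1}\tr\lambda|\lambda'|\le\rho_*(T)\lambda'^2+CL^{-2}\tr$, and $\int\tr=M$. Where $\lambda>16$, we use $\lambda\le2(\lambda-8)_+$ and
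\[
 \int(\rho-\tr)(\lambda-8)_+|\lambda'|=-\frac c2\int(\lambda-8)_+(\lambda'|\lambda'|)'=\frac c2\int_{\{\lambda>8\}}|\lambda'|^3\ge0 .
\]
This proves \eqref{est:quantum}.

For \eqref{est:nu} we need two more consequences of \eqref{eqn:EL}. The first is
\begin{equation}\label{eqn:id1}
 \int\tr\lambda^2+2c\int\lambda\lambda'^2=\int\rho\lambda^2 .
\end{equation}
For the second, multiply the equation for $\lambda''$ by $\lambda''/\lambda$ and integrate by parts:
\begin{equation}\label{eqn:id2}
 c\int\frac{\lambda''^2}\lambda=\frac12\int\rho_*''(T)\lambda^3+\int\Big(\rho'\frac{\lambda'}\lambda-\rho\frac{\lambda'^2}{\lambda^2}\Big)\le\frac1{2L^2}\int\tr\lambda^2+2K .
\end{equation}

Define $Q$ by $Q(T(v))=c\lambda'(v)$. By \eqref{eqn:EL}, the distribution function of $\nu$ is $m_*-Q$. With $V_*=W*\rho_*$, we thus have
\[
 P[\nu]-P[\rho_*]=\int V_*'Q+c_\gamma\int|k|^{1+\gamma}|\widehat Q|^2dk .
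\]
Splitting the following integral at $y=L$, and using \eqref{est:target} and $\rho_*\ge0$, gives
\[
 -V_*''(z)=\gamma(\gamma+1)\int_0^\infty\frac{2\rho_*(z)-\rho_*(z+y)-\rho_*(z-y)}{y^{2+\gamma}}\,dy\le CL^{-1-\gamma}\rho_*(z).
\]
Consequently
\[
 \int V_*'Q=c\int V_*'(T)\lambda\lambda'=-\frac c2\int V_*''(T)\lambda^3\le CcL^{-1-\gamma}\int\tr\lambda^2 .
\]
For the quadratic term,
\[
 \int|k|^{1+\gamma}|\widehat Q|^2\le L^{-1-\gamma}\|Q\|_{L^2}^2+L^{1-\gamma}\|Q'\|_{L^2}^2
 =c^2L^{-1-\gamma}\int\lambda\lambda'^2+c^2L^{1-\gamma}\int\frac{\lambda''^2}\lambda .
\]
Now \eqref{eqn:id1} and \eqref{eqn:id2} give \eqref{est:nu}.
\end{proof}

\subsection{The virial inequality}
The next lemma controls the region where $\lambda$ is large. Near a point of that region, either there is much mass, which makes $B$ large, or $\lambda$ stays large on a long interval, which makes $I$ large.

\begin{lemma}\label{lem:absorption}
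For every $a>0$,
\[
 \int_{\{\lambda\ge8\}}\rho\lambda\big(\lambda+a|\lambda'|\big)\le C\Big(\frac{a^{1+\gamma}}cB+\frac I{a^2}\Big).
\]
\end{lemma}
\begin{proof}
By reflection it suffices to treat the points $v$ with $\lambda(v)\ge8$ and $\lambda'(v)\ge0$. For $x\ge0$, put
\[
 p_v(x)=\lambda(v)+x\lambda'(v),\qquad n_v(x)=\int_v^{v+x}\rho .
\]
The integrand is then $\rho(v)\lambda(v)p_v(a)$. Since $\lambda''\ge-\rho/c$,
\begin{equation}\label{est:convex}
 \lambda(v+x)\ge p_v(x)-x\,n_v(x)/c .
\end{equation}

Suppose first that $x\,n_v(x)\ge\frac c2p_v(x)$ for some $x\in(0,a]$, and let $x_0$ be the least such $x$. By \eqref{est:convex}, $\lambda\ge\lambda(v)/2\ge4$ on $[v,v+x_0]$. Hence
\[
 \int|v-y|^{-\gamma}\beta\Big(\frac{T(v)-T(y)}{v-y}\Big)\rho(y)\,dy\ge\frac{\lambda(v)\,n_v(x_0)}{Cx_0^\gamma}\ge\frac{c\,\lambda(v)\,p_v(a)}{Ca^{1+\gamma}} .
\]
In the last step we used that $x^{-1-\gamma}p_v(x)$ is decreasing. So these points contribute at most $Ca^{1+\gamma}B/c$.

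Let $G$ be the set of the remaining points. For $v\in G$ we have $n_v(a)\le c\,p_v(a)/(2a)$. By \eqref{est:convex}, we also have $\lambda\ge\max\{4,p_v(a)/4\}$ on $[v+a/2,v+a]$. For $i\in\mathbb Z$, put
\[
 G_i=G\cap[ia,(i+1)a),\qquad A_i^3=\frac1a\int_{ia}^{(i+2)a}(\lambda-1)_+^3 .
\]
Then $\lambda(v)\le p_v(a)\le CA_i$ on $G_i$. Moreover $\int_{G_i}\rho\le\sup_{v\in G_i}n_v(a)\le CcA_i/a$. Thus $G$ contributes at most $Cca^{-1}\sum_iA_i^3$, which is at most $CI/a^2$ by \eqref{est:I}.
\end{proof}

\begin{proposition}\label{prop:virial}
At every time at which $\varepsilon:=g(s)cL^{1-\gamma}\le1$, we have
\[
 I''+g\big(P[\rho]-P[\rho_*]\big)\le(2+C\varepsilon)K+CML^{-2}+C\varepsilon^{-3/\gamma}L^{-4}I .
\]
\end{proposition}
\begin{proof}
By Lemmas \ref{lem:second} and \ref{lem:errors}, the left side is at most
\[
 (2+C\varepsilon)K+CML^{-2}-gB+C\int_{\{\lambda\ge8\}}\rho\lambda\big(L^{-2}\lambda+L^{-1}|\lambda'|\big).
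\]
For $0<a\le L$, Lemma \ref{lem:absorption} bounds the last term by
\[
 C_1\Big(\frac{a^\gamma}{cL}B+\frac I{a^3L}\Big)=\frac{C_1}\varepsilon\Big(\frac aL\Big)^\gamma gB+\frac{C_1I}{a^3L},
\]
where $C_1=C_1(\gamma)\ge1$. We choose $a=(\varepsilon/C_1)^{1/\gamma}L$.
\end{proof}

\section{Nonlinear estimates}\label{sec:nonlinear}
Set
\[
 \kappa=\frac{1-\gamma}{15},\qquad
 \alpha_*=\begin{cases}1-2\gamma,&\gamma\le\frac12,\\-\min\{\frac{2\gamma-1}3,\frac\kappa2\},&\gamma>\frac12 .\end{cases}
\]
We first choose the parameters in Proposition \ref{prop:virial} on a window of times.

\begin{lemma}\label{lem:window}
Let $A\ge2$ and $0<\eta<1$. There is $\sigma_0\in(0,1/A]$ with the following property. Let $0<\sigma\le\sigma_0$, let $\varrho$ be admissible, and put $L=\sigma^{1/2-\kappa}$ and $S=S_L[\varrho]$. Then there is $I\in C^2([\sigma,A\sigma])$ such that
\begin{gather}
 0\le s^{-2}I\le\tfrac{1+\eta}2s^{-2}d(\rho,\varrho)^2+\eta gS+s^{-1+\kappa/2},\label{est:wa}\\
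 I''+g\big(P[\rho]-P[\varrho]+S\big)\le(2+\eta)K+\eta s^{-2}I+s^{-1+\kappa/2}.\label{est:wb}
\end{gather}
\end{lemma}
\begin{proof}
Choose $c$ so that $g(\sigma)cL^{1-\gamma}=\sigma^{\gamma\kappa/3}$. On the window we then have
\[
 \varepsilon\le\sigma^{\gamma\kappa/3},\qquad\varepsilon^{-3/\gamma}L^{-4}\lesssim_A\sigma^{-2+3\kappa},\qquad L^{-2}=\sigma^{-1+2\kappa}.
\]
Since $P[\rho_*]=P[\varrho]-S$, Proposition \ref{prop:virial} gives \eqref{est:wb} for small $\sigma$.

Next apply Lemma \ref{lem:smoothing} with $r=\sigma^{-\gamma-\kappa}L^{1+\gamma}\le\sigma^{(1-\gamma)/2-3\kappa}$. This gives
\[
 d(\varrho,\rho_*)^2\lesssim\sigma^{\gamma+\kappa}S+\sigma^{1+\kappa}.
\]
By \eqref{est:I}, $2I\le(1+\eta)d(\rho,\varrho)^2+(1+\eta^{-1})d(\varrho,\rho_*)^2$. As $s^2g=s^\gamma$, we obtain \eqref{est:wa} for small $\sigma$.
\end{proof}

\subsection{Energy estimates}
Fix a nonnegative $\chi\in C_c^\infty((0,1))$ of integral one. With $N=\log A$, put
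\[
 \chi_\sigma(s)=N^{-1}\chi\big(N^{-1}\log(s/\sigma)\big),\qquad\mathbf 1_\sigma=N^{-1}\mathbf 1_{[\sigma,A\sigma]} .
\]
For each $s$, both functions have integral one with respect to $d\sigma/\sigma$. For $N\ge1$ we have $\chi_\sigma\lesssim\mathbf 1_\sigma$ and $|s\chi_\sigma'|+|s^2\chi_\sigma''|\lesssim N^{-1}\mathbf 1_\sigma$.

\begin{proposition}\label{prop:averaged}
For every $\alpha>\alpha_*$, we have $\int_0^1s^\alpha K\,ds<\infty$.
\end{proposition}
\begin{proof}
The claim holds for $\alpha=1-\gamma$. Fix $\alpha_1\in(\alpha_*,1-\gamma)$. It suffices to find $\theta>0$ such that, for every $\alpha\in[\alpha_1,1-\gamma]$, the claim for $\alpha$ implies the claim for $\alpha-\theta$. We require from the start that $\alpha_1-\theta>-\kappa/2$.

Assume the claim for $\alpha$. For $s_1>0$, let $\omega(s)=s^\alpha(s+s_1)^{-\theta}$. Then $\int_0^1\omega K<\infty$, and
\begin{equation}\label{est:weight}
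 \alpha-\theta\le s\omega'/\omega\le\alpha,\qquad s^2\omega''/\omega=\alpha(\alpha-1)+O(\theta).
\end{equation}
Below, $C$ is independent of $\theta$ and $s_1$, while $C_\theta$ is independent of $s_1$. Take $N=1/\theta$. Then
\[
 -(\omega\chi_\sigma)''\le\omega s^{-2}\big(\alpha_+(1-\alpha)\chi_\sigma+C\theta\,\mathbf 1_\sigma\big).
\]

\emph{Upper bound for $H$.} Apply Lemma \ref{lem:window} with $\varrho=\rho_\infty$ and $\eta\le\theta$. By \eqref{est:limit}, $H\le K+g(P[\rho]-P[\rho_\infty])$. Multiply \eqref{est:wb} by $\omega\chi_\sigma$, integrate by parts twice, and insert \eqref{est:wa}. The number $S$ does not depend on $s$, and $\omega g$ varies on the window by a factor depending only on $A$. So the terms containing $\eta gS$ are absorbed by the left side once $\eta$ is small in terms of $A$. With $D(s)=d(\rho(s),\rho_\infty)$, we obtain
\[
 \int\omega\chi_\sigma H\le(3+\theta)\int\omega\chi_\sigma K+\int\omega\frac{D^2}{s^2}\Big(\frac{\alpha_+(1-\alpha)}2\chi_\sigma+C\theta\,\mathbf 1_\sigma\Big)+C\int\omega\,\mathbf 1_\sigma s^{-1+\kappa/2}.
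\]
By \eqref{est:limit} and \eqref{est:weight},
\[
 \omega^{1/2}s^{-1}D\le s^{\alpha/2-1}\int_0^s\tau^{-\alpha/2}(2\omega K)^{1/2}d\tau .
\]
Hardy's inequality therefore gives $\int_0^1\omega s^{-2}D^2\le8(1-\alpha)^{-2}\int_0^1\omega K$. Integrating the window inequality over $0<\sigma<\sigma_0$ against $d\sigma/\sigma$, and using $H\ge0$, we find
\begin{equation}\label{est:upper}
 \int_0^{\sigma_0}\omega H\le\Big(3+\frac{4\alpha_+}{1-\alpha}+C\theta\Big)\int_0^1\omega K+C_\theta .
\end{equation}

\emph{Lower bound for $H$.} Put $q=1-\gamma-\alpha+\theta\ge\theta$. By \eqref{est:weight}, $\omega(s)\ge\omega(\tau)(s/\tau)^{\alpha-\theta}$ for $s\ge\tau$. So \eqref{def:H} and Fubini's theorem give
\begin{equation}\label{est:lower}
 \int_0^{\sigma_0}\omega H\ge\frac{2-\gamma}q\int_0^{\sigma_0}\omega K\big(1-(\tau/\sigma_0)^q\big)\,d\tau\ge(1-\theta)\frac{2-\gamma}q\int_0^1\omega K-C_\theta .
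\end{equation}

\emph{Comparison.} A direct computation shows that
\[
 2-\gamma-(1-\gamma-\alpha)\Big(3+\frac{4\alpha_+}{1-\alpha}\Big)=
 \begin{cases}\dfrac{(1+\alpha)(\alpha+2\gamma-1)}{1-\alpha},&\alpha\ge0,\\[1ex]3\alpha+2\gamma-1,&\alpha\le0 .\end{cases}
\]
This has a positive lower bound on $[\alpha_1,1-\gamma]$. Hence, for small $\theta$ independent of $\alpha$, the coefficient in \eqref{est:lower} exceeds the one in \eqref{est:upper}. It follows that $\int_0^1\omega K$ is bounded uniformly in $s_1$. Letting $s_1\to0$ proves the claim for $\alpha-\theta$.
\end{proof}

A second choice of target removes the average in time, and also controls the high frequencies of the density.

\begin{proposition}\label{prop:pointwise}
Let $\alpha_*<\alpha<1-\gamma$. For $0<s\le1$ and $1\le R\le s^{-1/2}$,
\begin{equation}\label{est:pointwise}
 K(s)\lesssim s^{-1-\alpha},\qquad\int_{|k|\ge R}|k|^{\gamma-1}|\widehat\rho(s,k)|^2dk\lesssim R^{-2(1-\gamma-\alpha)}.
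\end{equation}
\end{proposition}
\begin{proof}
By Proposition \ref{prop:averaged} and \eqref{est:limit},
\[
 \int_\sigma^{2\sigma}K\lesssim\sigma^{-\alpha},\qquad d(\rho(s),\rho_\infty)^2\lesssim s^{1-\alpha}.
\]
Apply Lemma \ref{lem:window} with $A=2$, with $\eta$ small and fixed, and with $\varrho=\rho(s_0)$, where $s_0\le\sigma\le\sigma_0$. Since $\mathcal E$ is nondecreasing, for $s\in[\sigma,2\sigma]$ we have
\[
 P[\rho(s)]-P[\varrho]\ge K(s_0)/g(s_0)-K(s)/g(s).
\]
Test \eqref{est:wb} against $\chi_\sigma$ and use \eqref{est:wa}, absorbing the terms $\eta gS$ as before. Since $\alpha>-\kappa/2$ and $\int\chi_\sigma g\sim\sigma^{\gamma-1}$, the result is
\[
 K(s_0)/g(s_0)+S_L[\rho(s_0)]\lesssim\sigma^{1-\gamma-\alpha},\qquad L=\sigma^{1/2-\kappa}.
\]
The choice $\sigma=s_0$ gives the first bound. The choice $\sigma=R^{-2}$ gives the second, by \eqref{def:S} and $L\ge1/R$. In the remaining cases $s$ is bounded below, or $R$ is bounded above, and \eqref{eqn:energy} suffices.
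\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
We may assume that $\epsilon$ is small. Take $\alpha=1-2\gamma+\epsilon$. The upper bound for $\|Ju\|_{L^2}=(2K)^{1/2}$ and the rate in the Wasserstein distance follow from \eqref{est:pointwise} and \eqref{est:limit}.

For the lower bound, \eqref{eqn:momentum} gives $\frac d{ds}\int vj=2K+\gamma gP[\rho]$. Because the second moments are bounded, $P[\rho]\gtrsim1$ and $|\int vj|\lesssim K^{1/2}$. Integrating over $[s,1]$ gives $1+K(s)^{1/2}\gtrsim s^{\gamma-1}$.

Finally, let $\gamma>\frac{3-\sqrt5}2$. Then $(1-\gamma)^2<\gamma$ and $\gamma>\frac13$. With $\ell=s^{1-\gamma+\epsilon}$,
\[
 \|\rho-\Lambda_\ell*\rho\|_{L^1}\lesssim\ell K^{1/2}\lesssim s^{\epsilon/2}.
\]
Summing \eqref{est:pointwise} over dyadic $R$, and treating $|k|\ge s^{-1/2}$ separately, we get
\[
 \|\Lambda_\ell*\rho\|_{H^\epsilon}^2\lesssim1+\sum_{R\ge1}R^{1-3\gamma+4\epsilon}+\ell^{-(1-\gamma+2\epsilon)}s^{\gamma-\epsilon}\lesssim1 .
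\]
With the bound on the second moments, this shows that every sequence $\rho(s_n)$, $s_n\to0$, has a subsequence converging in $L^1$. The limit must be $\rho_\infty$.
\end{proof}

\subsection{Dispersive decay bounds}
From now on $\gamma>\frac12$. We fix $\delta_0=-\alpha_*/2>0$ and use \eqref{est:pointwise} with $\alpha=-\delta_0$. In particular,
\begin{equation}\label{est:K}
 K(s)\lesssim s^{-1+\delta_0}.
\end{equation}
We claim that $\rho(s)$ is bounded in $H^{\delta_0/2}$. For $|k|\le s^{-1/2}$, sum \eqref{est:pointwise} dyadically. For $s^{-1/2}\le|k|\le s^{-1}$, use \eqref{est:pointwise} with $R=s^{-1/2}$ and the inequality $|k|^{\delta_0}\le s^{-(1-\gamma+\delta_0)}|k|^{\gamma-1}$. For $|k|\ge s^{-1}$, use
\[
 \|\rho'\|_{L^2}^2\lesssim\|\psi\|_{L^\infty}^2K\lesssim K^{3/2}\lesssim s^{-3/2}.
\]
This proves the claim. By Sobolev embedding, there is $p_0=p_0(\gamma)>4$ such that
\begin{equation}\label{est:Lp}
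 \sup_{0<s\le1}\|\psi(s)\|_{L^2\cap L^{p_0}}<\infty .
\end{equation}
In view of \eqref{def:b}, the bounds \eqref{est:K} and \eqref{est:Lp} prove \eqref{est:decay}.

\section{Modified scattering}\label{sec:modified}\label{sec:scattering}
Fix an integer $n\ge0$, and put $\sigma=2^{-n-1}$ and $\ell=2^{-n/2}$. We work on the interval $s\in[\sigma,2\sigma]$, and write $\Phi(s)$ for the function \eqref{def:Phi} at time $1/s$. Thus $\partial_s\Phi=-g\Lambda_\ell*V$. Set
\[
 \overline\rho=\Lambda_\ell*\rho,\qquad\mathcal Q=\int|k|^{\gamma-1}\min\{1,|\ell k|^{1+\gamma}\}|\widehat\rho|^2dk .
\]
Since $1+\gamma>2(1-\gamma+\delta_0)$, dyadic summation of \eqref{est:pointwise} gives
\begin{equation}\label{est:Q}
 g\mathcal Q\lesssim g\,\ell^{2(1-\gamma+\delta_0)}\lesssim\sigma^{-1+\delta_0}.
\end{equation}
The following lemma allows us to replace $\rho$ by its local average in the force term of \eqref{eqn:hydro}.

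\begin{lemma}\label{lem:force}
Let $\mathcal D(v,w)=\int_w^v\big(\rho(y)-\overline\rho(w)\big)V'(y)\,dy$. Then
\[
 \iint\Lambda_\ell(v-w)|\mathcal D(v,w)|\,dv\,dw\lesssim\mathcal Q .
\]
\end{lemma}
\begin{proof}
Write $\rho=\rho_1+\rho_2$, where $\widehat{\rho_1}=\mathbf 1_{|k|\le1/\ell}\,\widehat\rho$. Let $V_i=W*\rho_i$, and let $m_2$ be the antiderivative of $\rho_2$ in $L^2$. By Plancherel's theorem,
\begin{align*}
 \|\rho_1-\overline\rho\|_{L^2}+\ell\|\rho_1'\|_{L^2}+\ell^{-1}\|m_2\|_{L^2}&\lesssim\ell^{(\gamma-1)/2}\mathcal Q^{1/2},\\
 \|V_2\|_{L^2}+\ell\|V_1'\|_{L^2}+\ell^2\|V_1''\|_{L^2}&\lesssim\ell^{(1-\gamma)/2}\mathcal Q^{1/2}.
\end{align*}
In particular, $\|\rho_1(\cdot+h)-\overline\rho\|_{L^2}\lesssim(1+|h|/\ell)\,\ell^{(\gamma-1)/2}\mathcal Q^{1/2}$.

Next, $V_2=c_1\int_0^\infty\mu^\gamma\phi_\mu\,d\mu$, where $\phi_\mu=(\mu^2-\partial_v^2)^{-1}\rho_2$ and $c_1=c_1(\gamma)>0$. Hence $\rho_2V_2'=F'$, with
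\[
 F=\frac{c_1}2\int_0^\infty\mu^\gamma\big(\mu^2\phi_\mu^2-\phi_\mu'^2\big)\,d\mu,\qquad\|F\|_{L^1}\le\frac12\int\rho_2V_2\lesssim\mathcal Q .
\]
With $f_w=\rho_1-\overline\rho(w)$, we therefore have
\[
 \big(\rho-\overline\rho(w)\big)V'=f_wV_1'-\rho_1'V_2-m_2V_1''+\big(f_wV_2+m_2V_1'+F\big)' .
\]
Integrate from $w$ to $w+h$ and apply Cauchy--Schwarz in $w$. This gives
\[
 \int|\mathcal D(w+h,w)|\,dw\lesssim(1+|h|/\ell)^2\mathcal Q,
\]
and it remains to integrate against $\Lambda_\ell(h)\,dh$.
\end{proof}

\begin{proposition}\label{prop:Cauchy}
For $s_1,s_2\in[\sigma,2\sigma]$,
\[
 \big\|e^{-i\Phi(s_1)}\psi(s_1)-e^{-i\Phi(s_2)}\psi(s_2)\big\|_{L^2}\lesssim\sigma^{\delta_0/42}.
\]
\end{proposition}
\begin{proof}
Let $\eta\in(0,1)$, to be chosen at the end. Fix a smooth $\varphi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The truncation $f(z)=\varphi(\eta|z|^2)z$ commutes with multiplication by phases. As a map of real vector spaces it satisfies
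\[
 |f|\lesssim\eta^{-1/2},\qquad|Df|+|D^2f|\lesssim1 .
\]
For a given center $w$, write
\[
 \EE h=\int\Lambda_\ell(v-w)h(v)\,dv,\qquad\overline\rho=\overline\rho(w)=\EE\rho,\qquad\mathfrak e=\EE|\psi'|^2 .
\]
Note that $\int\mathfrak e\,dw=2K$. By \eqref{est:Lambda},
\begin{equation}\label{est:Poincare}
 \EE|h-h(w)|\lesssim\ell\,\EE|h'| .
\end{equation}
Define
\[
 \Theta(v)=\int_w^vj,\qquad\vartheta=\frac{\Theta-\EE\Theta}{\overline\rho},\qquad Z=\EE\big[e^{-i\vartheta}f(\psi)\big],\qquad Y=\big(1-\varphi(\overline\rho/\eta)\big)Z .
\]
We regard $Y$ and $Z$ as functions of $(s,w)$. From \eqref{eqn:hydro}, \eqref{est:Lambda} and \eqref{est:Poincare},
\begin{equation}\label{est:local}
 \EE|\vartheta|\lesssim\ell\,(\mathfrak e/\overline\rho)^{1/2},\qquad|\partial_s\overline\rho|+|\EE\rho''|\lesssim\ell^{-1}(\overline\rho\,\mathfrak e)^{1/2}.
\end{equation}

\emph{Step 1: $Y$ is close to $\psi$.} Where $\overline\rho\ge\eta$, the bounds \eqref{est:Poincare} and \eqref{est:local} give $|Z-f(\psi(w))|\lesssim\eta^{-1}\ell\,\mathfrak e^{1/2}$. Also $\|\rho-\overline\rho\|_{L^1}\lesssim\ell K^{1/2}$. Using \eqref{est:low}, \eqref{est:K} and \eqref{est:Lp}, we get
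\begin{equation}\label{est:Yclose}
 \|Y-\psi\|_{L^2}^2\lesssim\eta^{-2}\ell^2K+\int_{\{\overline\rho\le2\eta\}}\rho+\int_{\{\rho\ge1/\eta\}}\rho\lesssim\eta^{-2}\sigma^{\delta_0/2}+\eta^{2/3}.
\end{equation}

\emph{Step 2: the equation for $Y$.} Suppose first that $\psi$ is an $H^3$ solution of \eqref{eqn:psi} on $[\sigma,2\sigma]$. We have
\[
 \int_w^v\rho V'=\overline\rho\,\big(V(v)-V(w)\big)+\mathcal D(v,w).
\]
With $\mathcal R=|\psi'|^2-\frac14\rho''+g\mathcal D(\cdot,w)$, it follows from \eqref{eqn:hydro} that
\[
 \partial_s\vartheta=-g(V-\EE V)-\overline\rho^{\,-1}\big(\mathcal R-\EE\mathcal R+\vartheta\,\partial_s\overline\rho\big).
\]
Moreover $\partial_sf(\psi)=\frac12Df(\psi)[i\psi'']-igVf(\psi)$. In $\partial_sZ$ the two terms containing $V(v)$ cancel, leaving
\begin{equation}\label{eqn:Z}
 \partial_sZ+ig(\EE V)Z=\frac12\EE\big[e^{-i\vartheta}Df(\psi)[i\psi'']\big]
 +\frac i{\overline\rho}\,\EE\big[e^{-i\vartheta}f(\psi)\big(\mathcal R-\EE\mathcal R+\vartheta\,\partial_s\overline\rho\big)\big].
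\end{equation}

We estimate this where $\overline\rho\ge\eta$. The functions $f(\psi)$ and $Df(\psi)$ vanish unless $\rho\le2/\eta$, and on that set
\[
 |\vartheta'|=|j|/\overline\rho\lesssim\eta^{-3/2}|\psi'|,\qquad|\rho'|\lesssim\eta^{-1/2}|\psi'| .
\]
Integrating by parts once, and using $|\Lambda_\ell'|\le\Lambda_\ell/\ell$, we obtain
\begin{align*}
 \big|\EE\big[e^{-i\vartheta}Df(\psi)[i\psi'']\big]\big|&\lesssim\ell^{-1}\mathfrak e^{1/2}+\eta^{-3/2}\mathfrak e,\\
 \overline\rho^{\,-1}\big|\EE\big[e^{-i\vartheta}f(\psi)\rho''\big]\big|&\lesssim\eta^{-2}\ell^{-1}\mathfrak e^{1/2}+\eta^{-7/2}\mathfrak e .
\end{align*}
By \eqref{est:local}, the other terms in \eqref{eqn:Z} are bounded by a multiple of
\[
 \eta^{-3/2}\big(\mathfrak e+\ell^{-1}\mathfrak e^{1/2}+g\,\EE|\mathcal D|\big).
\]
The same bound holds for $Z\,\partial_s\varphi(\overline\rho/\eta)$. Since $\partial_s\Phi=-g\,\EE V$, we conclude that
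\[
 \big|\partial_s(e^{-i\Phi}Y)\big|\lesssim\eta^{-4}\,\mathbf 1_{\{\overline\rho\ge\eta\}}\big(\mathfrak e+\ell^{-1}\mathfrak e^{1/2}+g\,\EE|\mathcal D|\big).
\]
The set $\{w:\overline\rho\ge\eta\}$ has measure at most $M/\eta$. Integrating in $w$ and $s$, and using Lemma \ref{lem:force}, we get
\begin{equation}\label{est:YL1}
 \big\|(e^{-i\Phi}Y)(s_1)-(e^{-i\Phi}Y)(s_2)\big\|_{L^1}\lesssim\eta^{-5}\int_\sigma^{2\sigma}\big(K+\ell^{-1}K^{1/2}+g\mathcal Q\big)\,ds .
\end{equation}
Here the constant depends on the solution only through its mass. The right side is continuous under convergence in $C([\sigma,2\sigma];H^1)$, and $Y$ and the increments of $\Phi$ converge pointwise. So \eqref{est:YL1} extends to our solution by approximation and Fatou's lemma.

\emph{Step 3: conclusion.} By \eqref{est:K} and \eqref{est:Q}, the right side of \eqref{est:YL1} is $O(\eta^{-5}\sigma^{\delta_0/2})$. Since $|Y|\lesssim\eta^{-1/2}$, combining this with \eqref{est:Yclose} gives
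\[
 \big\|e^{-i\Phi(s_1)}\psi(s_1)-e^{-i\Phi(s_2)}\psi(s_2)\big\|_{L^2}^2\lesssim\eta^{-6}\sigma^{\delta_0/2}+\eta^{2/3}.
\]
We take $\eta=\sigma^{\delta_0/14}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Sum Proposition \ref{prop:Cauchy} over the dyadic intervals and take complex conjugates. We obtain $u_\infty\in L^2$, with $\|u_\infty\|_{L^2}^2=M$, such that
\[
 \|b(t)-e^{-i\Phi(t)}\widehat{u_\infty}\|_{L^2}\lesssim t^{-\delta_0/42}.
\]
By \eqref{est:Lp} and Fatou's lemma, $\widehat{u_\infty}\in L^{p_0}$. Interpolation gives $\delta=\delta(\gamma)\in(0,\delta_0/42]$ with
\begin{equation}\label{est:final}
 \|b(t)-e^{-i\Phi(t)}\widehat{u_\infty}\|_{L^p}\lesssim t^{-\delta},\qquad2\le p\le4 .
\end{equation}
By \eqref{def:b}, this is \eqref{est:formula}.

Next let $h(t)=e^{-it\partial_x^2/2}u(t)$. Then $b(t)$ is the Fourier transform of $e^{ix^2/(2t)}h(t)$, and $\|xh\|_{L^2}=\|Ju\|_{L^2}$. Hence
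\[
 \|b(t)-\widehat h(t)\|_{L^2}\lesssim t^{-1/2}\|Ju(t)\|_{L^2}\lesssim t^{-\delta_0/2}.
\]
Together with \eqref{est:final}, this proves \eqref{est:ms}.

Finally, $\rho_\infty=|\widehat{u_\infty}|^2$, and \eqref{est:final} gives $\||b(\tau)|^2-\rho_\infty\|_{L^1\cap L^2}\lesssim\tau^{-\delta}$. Since $\gamma>\frac12$, we have $W\in L^1+L^2$. Young's inequality and Plancherel's theorem yield
\[
 \big\|\Lambda_{\ell(\tau)}*W*|b(\tau)|^2-W*\rho_\infty\big\|_{L^2}\lesssim\tau^{-\delta}+\ell(\tau)^{1-\gamma}\|\rho_\infty\|_{L^2}\lesssim\tau^{-\delta},
\]
because $\delta<(1-\gamma)/2$. Multiplying by $\tau^{-\gamma}$ and integrating over $[1,t]$ gives \eqref{est:phase}.
\end{proof}

\end{document}
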